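# The Floer complex is the Morse complex of a flow on the loop space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hecht proved that on the standard torus the Morse complex of the Hamiltonian action is isomorphic to the Floer complex. For every closed symplectic manifold we give an explicit weak $H^{1/2}$ metric on the $H^1$ loop space in which the action has a smooth, complete gradient flow with hyperbolic rest points. If the manifold is aspherical or monotone and a parameter in the metric is large, the rigid flow lines are in bijection with the rigid Floer trajectories. The Morse complex is then *equal* to the Floer complex. The same holds for Liouville manifolds.

## 1. Introduction

### 1.1 Previous results

Floer's equation [F] is formally the $L^2$ gradient equation of the Hamiltonian action, but it does not define a flow. On $\mathbb T^{2n}$ the action does have a gradient flow on the space of $H^{1/2}$ loops, and a Morse complex in the sense of Abbondandolo and Majer [AM1]. Hecht [H] proved that, after a generic perturbation of the gradient, this complex is isomorphic over $\mathbb Z/2$ to the Floer complex for the constant complex structure $J_0$. He raised the problem of treating more general manifolds.

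The obstacle is that $H^{1/2}$ loops in a general manifold do not form a Hilbert manifold; see [ASk]. Asselle and Starostka [ASt] overcame this for cotangent bundles, with Hamiltonians quadratic at infinity, by using the linear structure of the fibres. They identify their Morse homology with Floer homology and leave a direct comparison of the complexes open.

Other comparison theorems replace the Hamiltonian action by a different functional. They use the Lagrangian action for cotangent bundles [AS, SW], or Clarke's dual action for convex Hamiltonians on $\mathbb R^{2n}$ [AK, AEK]. I know of no earlier construction of a Morse complex from a flow for the action on general closed aspherical or monotone manifolds.

### 1.2 The flow

Let $(M^{2n},\omega)$ be closed and connected, and let $S^1=\mathbb R/\mathbb Z$. Let $H\in C^\infty(S^1\times M)$, with $\iota_{X_H}\omega=-dH$, and let $J=(J_t)$ be a loop of compatible almost complex structures. Let $\mathcal L$ be a union of components of the Hilbert manifold $H^1(S^1,M)$. Assume that the 1-periodic orbits in $\mathcal L$ are nondegenerate. They form a finite set $\mathcal P$.

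The pullback of $TM$ to $S^1\times M$ is Hermitian for $J_t$ and $\omega(\cdot,J_t\cdot)$. Fix a unitary connection $\nabla$ on it. Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $L^2$ product and norm along a loop. For $x\in\mathcal L$ put
$$\gamma(x)=J_t(\dot x-X_H(x)),\qquad \rho(x)=1+\|\gamma(x)\|^2,\qquad D_x=J_t\nabla_t .$$
The closed 1-form $\langle\gamma,\cdot\rangle$ is the differential of the possibly multivalued action.

Fix a smooth function $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi(r)\ge\max(1,r)$. For $\lambda\ge1$ define
$$m_\lambda(x)=\lambda\,\chi\big(\rho(x)/\sqrt\lambda\big),\qquad V_\lambda(x)=-\big(m_\lambda(x)^2+D_x^2\big)^{-1/2}\gamma(x).$$
Thus $V_\lambda$ is the negative gradient of the action for the weak metric $\langle(m_\lambda^2-\nabla_t^2)^{1/2}\cdot,\cdot\rangle$. The function $m_\lambda$, which we call the *mass*, satisfies
$$m_\lambda\ge\max(\lambda,\sqrt\lambda\,\rho),\qquad m_\lambda=\lambda\ \text{ where }\rho\le\sqrt\lambda/2. \tag{1}$$

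We also allow the *Liouville case*. Here $M$ is the completion of a Liouville domain. Outside a compact set, $J$ and $\nabla$ are invariant under the Liouville flow, and $H$ is linear with a positive slope that is not a Reeb period. The proofs are written for closed $M$, and §7.2 gives the changes.

### 1.3 New results

**Theorem A.** *For every $\lambda\ge1$, the vector field $V_\lambda$ on $\mathcal L$ is smooth and complete. Its zero set is $\mathcal P$, every zero is hyperbolic, and the action strictly decreases along nonconstant orbits.*

A path $u$ in $\mathcal L$ from $x\in\mathcal P$ to $y\in\mathcal P$ has an energy $E(u)$, the drop of the action along it. It also has an index $\mu(u)$, the difference of the Conley–Zehnder indices in a trivialisation along $u$. Both depend only on the homotopy class of the path.

A *Floer trajectory* is a finite-energy solution of $\partial_su+\gamma(u)=0$. A *broken* trajectory is a finite chain of one or more nonconstant trajectories with matching ends. From now on $(H,J)$ is *regular*: the linearised operator at each Floer trajectory is onto. This is a generic condition [FHS].

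**Theorem B (main theorem).** *Assume one of the following.*

* *(a) The action is single-valued on $\mathcal L$. This includes contractible loops when $\omega|_{\pi_2(M)}=0$, and all loops in the Liouville case.*
* *(b) $M$ is closed, $\omega=\tau c_1$ on $\pi_2(M)$ with $\tau>0$, and $\mathcal L$ consists of the contractible loops.*

*Then the following hold for all sufficiently large $\lambda$.*

1. *In case (a), all intersections $W^u(x)\cap W^s(y)$ for $V_\lambda$ are transverse and precompact, and have dimension $\mu(u)$ along a flow line $u$. In case (b), every nonconstant connecting flow line has $\mu\ge1$, and the same assertions hold for the part with $\mu\le2$ when $x\ne y$.*
2. *Modulo translation, the flow lines of index one from $x$ to $y$ are finite in number. They are in bijection with the Floer trajectories of index one from $x$ to $y$, and the bijection preserves homotopy classes.*

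*Consequently the Morse complex of $V_\lambda$ over $\mathbb Z/2$ equals the Floer complex of $(H,J)$.*

Since homotopy classes are preserved, the equality also holds for capped orbits, with their grading and action filtration, and with local coefficients. It holds over $\mathbb Z$ when the flow lines are given the orientations induced from Floer theory as in §6.3.

Theorem B follows from a result that needs no monotonicity.

**Theorem C.** *Let $M$ be any closed symplectic manifold, or assume the Liouville case. Let $x\ne y$ in $\mathcal P$ and $E_0\in\mathbb R$. Suppose that no broken Floer trajectory from $x$ to $y$ has energy less than $E_0$. Let $\mathcal M_\lambda$ be the set of flow lines of $V_\lambda$ from $x$ to $y$ with energy at most $E_0$, and let $\mathcal M_\infty$ be the corresponding set of Floer trajectories. For all large $\lambda$:*

* *(i) Every $u\in\mathcal M_\lambda$ has $\mu(u)\ge1$. Along $u$, the manifolds $W^u(x)$ and $W^s(y)$ meet transversally in dimension $\mu(u)$.*
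* *(ii) The union of the flow lines in $\mathcal M_\lambda$ is precompact in $\mathcal L$.*
* *(iii) Modulo translation, $\mathcal M_\infty$ has finitely many elements of index one, and there is a bijection $v\mapsto v_\lambda$ onto those of $\mathcal M_\lambda$. Suitably parametrised, $v_\lambda(s)\to v(s)$ in $H^1$ as $\lambda\to\infty$, uniformly in $s\in\mathbb R$.*

In Hecht's setting we obtain equality in place of isomorphism, with no generic perturbation of the gradient, after passing to an equivalent inner product.

**Corollary D.** *Let $(H,J_0)$ be regular on $\mathbb T^{2n}$. Give the space of contractible $H^{1/2}$ loops the inner product $\langle(\lambda^2-\partial_t^2)^{1/2}\cdot,\cdot\rangle$. For large $\lambda$ the negative gradient flow of the action is Morse–Smale, and its Morse complex equals the Floer complex of $(H,J_0)$.*

The plan of matching trajectories in a singular limit follows Salamon and Weber [SW], who use a different limit. The main difficulty here is to exclude flow lines of a nonlocal equation that are far from all Floer trajectories. The growth of the mass achieves this in §3. Section 5 then turns the singular limit into a regular perturbation problem.

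### 1.4 Standard facts used

**(F1)** [S, HS] Floer trajectories converge exponentially, with all derivatives, to elements of $\mathcal P$. The energies of the nonconstant ones are bounded away from zero. The linearised Floer operator $W^{1,2}\to L^2$ along a cylinder with such ends is Fredholm of index $\mu$. By regularity, nonconstant trajectories have $\mu\ge1$, and those with $\mu=1$ are isolated modulo translation.

**(F2)** [AM2] Hyperbolic zeros of a smooth vector field on a Hilbert manifold have injectively immersed stable and unstable manifolds. These meet transversally along a connecting orbit if and only if the linearised equation is onto as an operator $C_0^1\to C_0$. Its kernel is the intersection of their tangent spaces. The subscript $0$ means vanishing at $\pm\infty$.

**(F3)** (Wente's lemma [He, §3.1].) If $u\in W^{1,2}_{\rm loc}$ on a planar domain, and $\Delta u$ is an $L^2_{\rm loc}$ function plus a finite sum of Jacobians of $W^{1,2}_{\rm loc}$ functions, then $u$ is continuous.

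Fix an embedding $M\subset\mathbb R^d$. Differences of loops are taken in $\mathbb R^d$.

## 2. Construction of the flow

### 2.1 Linear estimates

Put
$$b_m(z)=(1+z^2/m^2)^{-1/2},\qquad b_\infty=1,\qquad \sigma(z)=\max(-1,\min(1,z)).$$
In a unitary frame, $D_x$ has the form $D=i\partial_t+a_0$ on $L^2=L^2(S^1,\mathbb C^n)$, with $a_0$ Hermitian and square integrable. Diagonalising the holonomy gives a unitary $H^1$ change of frame after which $a_0$ is constant and diagonal, with entries in $[0,2\pi)$.

Hence $D$ has an orthonormal eigenbasis $(\phi_j)_{j\ge1}$ with $|\phi_j(t)|\equiv1$, whose eigenvalues satisfy $1+|z_j|\asymp j$. In the next lemma, Sobolev norms refer to this frame and constants depend only on $n$.

**Lemma 1.** *Let $1\le m<\infty$, and let $a$ be a Hermitian matrix function in $L^2$.*

* *(a) $\|b_m(D)\zeta\|_\infty\le C\sqrt m\,\|\zeta\|$ and $\|\zeta\|_{L^4}^2\le C\|\zeta\|\,\langle(1+|D|)\zeta,\zeta\rangle^{1/2}$.*
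* *(b) $\|\sigma(D+a)-\sigma(D)\|_{L^2\to L^2}\le C\|a\|_{L^1}$.*
* *(c) For $\|a\|\le c\sqrt m$, the difference $b_m(D+a)-b_m(D)$ is a convergent power series in $a$. For $0\le\kappa\le1$, its term of degree $j\ge1$ comes from a $j$-linear map into the operators $L^2\to H^\kappa$, of norm at most $Cm^\kappa(C/\sqrt m)^j$.*

*Proof.* (a) The first bound follows from Cauchy–Schwarz and $\sum b_m(z_j)^2\le Cm$. The second follows from $H^{1/4}\subset L^4$ and interpolation.

(b) Let $(\phi'_k,z'_k)$ be such an eigenbasis for $D+a$. Using complex inner products,
$$|z_k'-z_j|\,|\langle\phi_j,\phi'_k\rangle|=|\langle a\phi_j,\phi_k'\rangle|\le\|a\|_{L^1}.$$
Also $|\sigma(z')-\sigma(z)|\le5|z'-z|/(1+|z|+|z'|)$. So the matrix entries $(\sigma(z'_k)-\sigma(z_j))\langle\phi_j,\phi'_k\rangle$ of the difference are bounded by $C\|a\|_{L^1}/(j+k)$. Hilbert's inequality gives the claim.

(c) Let $\mathcal R_\pm=(D\mp i\nu)^{-1}$, where $\nu=m\cosh y$. The spectral theorem gives
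$$b_m(D)=\frac m{\pi i}\int_0^\infty(\mathcal R_+-\mathcal R_-)\,dy .$$
The eigenbasis gives $\|\mathcal R_\pm\|_{L^2\to L^\infty}\le C\nu^{-1/2}$ and $\|\mathcal R_\pm\|_{L^2\to H^\kappa}\le C\nu^{\kappa-1}$. The resolvents of $D+a$ are therefore $\sum_{j\ge0}\mathcal R_\pm(-a\mathcal R_\pm)^j$. The $j$-th term has multilinear norm at most $C\nu^{\kappa-1}(C\nu^{-1/2})^j$. Integrate in $y$. ∎

### 2.2 Charts

A *reference* is a smooth map $\bar u:\mathbb R\times S^1\to M$ with a unitary frame $\Phi$ along it, all derivatives being bounded. Constants in a chart will depend on the reference only through these bounds.

Using the exponential map of a fixed metric, write nearby loops as $u(s)=\exp_{\bar u(s)}(\Phi\xi(s))$. Here $\xi(s)$ lies in
$$U=\{\xi\in H^1(S^1,\mathbb C^n):\|\xi\|_\infty<r_0\},$$
with $r_0$ small and fixed. Extend $\Phi$ by radial $\nabla$-parallel transport. In this frame,
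$$\partial_su=Y:=P\partial_s\xi+c,\qquad \gamma=iP\partial_t\xi+c',\qquad D_u=D_0+a,\qquad D_0:=i\partial_t+\pi. \tag{2}$$
The coefficients $P,c,c'$ are smooth functions of $(s,t,\xi(t))$. The real matrix $P$ is invertible and equals $1$ at $\xi=0$. The Hermitian matrix $a$ is affine in $\partial_t\xi$, with coefficients of the same kind. Note that $D_0:H^1\to L^2$ is invertible.

### 2.3 Proof of Theorem A

*Smoothness.* By Lemma 1(c), the operator $T_m=(m^2+(D_0+a)^2)^{-1/2}:L^2\to H^1$ is smooth in $a$. The identity
$$T_m=T_{m_0}\big(1+(m^2-m_0^2)T_{m_0}^2\big)^{-1/2}$$
gives joint smoothness in $(m,a)$. In an $s$-independent chart, $V_\lambda=-P^{-1}T_{m_\lambda}\gamma$, which is therefore smooth. Clearly $\langle\gamma,V_\lambda\rangle<0$ unless $\gamma=0$.

*Completeness.* Along any $C^1$ path $u$ in $\mathcal L$,
$$\nabla_s\gamma=D_u\partial_su+F,\qquad[\nabla_s,D_u]=W,\qquad |F|+|W|\le C|\partial_su|(1+|\gamma|). \tag{3}$$
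Here $F$ collects the torsion and $\nabla X_H$ terms, and $W$ is multiplication by a curvature term. The pointwise bound uses $\partial_tu=X_H-J\gamma$.

By (1) and Lemma 1(a), $\|V_\lambda\|_\infty\le C(\rho/m_\lambda)^{1/2}\le C$. Also $\|DV_\lambda\|\le\|\gamma\|$. So $|\rho'|\le C\rho$ along orbits. On bounded time intervals $\rho$ is thus bounded, and so is the norm of $V_\lambda$ in $H^1(S^1,\mathbb R^d)$. Since $\mathcal L$ is closed in that space, the flow is complete.

*Hyperbolicity.* At $x\in\mathcal P$ we have $dV_\lambda=-(m^2+D^2)^{-1/2}A$. The Hessian $A$ is $L^2$-symmetric and injective, and differs from $D$ by a term of order zero. Thus $dV_\lambda$ is a compact perturbation of an involution of $H^1$, and its spectrum outside $\{\pm1\}$ consists of eigenvalues. These are nonzero. They are real because $dV_\lambda$ is symmetric for the weak metric. ∎

## 3. A small-energy estimate

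The mass is bounded above and below along each connecting orbit. After a change of time, connecting orbits are therefore solutions on $\mathbb R$ of
$$\partial_su=-B\gamma(u),\qquad B=b_{m_\lambda(u)}(D_u). \tag{4}$$
We use this parametrisation from now on, and call solutions of (4) *$\lambda$-solutions*. An $\infty$-solution is a smooth solution of Floer's equation. Sequences $\lambda_k\to\infty$ may take the value $\infty$.

The energy density is $e=\langle B\gamma,\gamma\rangle\ge\|\partial_su\|^2$, and $E(u)=\int e\,ds$.

**Proposition 2.** *There are $\hbar>0$ and $\lambda_0$ with the following property. If $\lambda_0\le\lambda\le\infty$, $0<r\le\hbar$, and a $\lambda$-solution on $[-r,r]$ has $\int_{-r}^re\le\hbar$, then*
$$\rho(u(0))\le32/r.$$

*Proof.* Write $m=m_\lambda(u(s))$ and $D=D_{u(s)}$, and put
$$\theta=\langle|D|B\gamma,\gamma\rangle,\qquad p=\langle\sigma(D)\gamma,\gamma\rangle .$$
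Then $|p|\le\rho$, and (3) reads $\nabla_s\gamma=-DB\gamma+F$.

*Step 1: the cubic term.* Let $\zeta$ be $\gamma$ or $\sigma(D)\gamma$. Split $\zeta=\zeta_l+\zeta_h$ into its spectral parts with $|D|\le m$ and $|D|>m$, and split $\gamma$ likewise. Then
$$\langle|D|\zeta_l,\zeta_l\rangle\le\sqrt2\,\theta,\qquad m\|\zeta_h\|^2\le\sqrt2\,\theta .$$
Lemma 1(a) gives
$$\int_{S^1}|B\gamma||\gamma||\zeta|\le\|B\gamma\|\,\|\gamma_l\|_{L^4}\|\zeta_l\|_{L^4}+\|B\gamma\|_\infty\big(\|\gamma_h\|\|\zeta\|+\|\gamma\|\|\zeta_h\|\big)\le C\rho\,(\rho+\theta)^{1/2}.$$
For $m=\infty$ the high parts are absent. Since $\rho\ge1$, it follows that $|\langle F,\zeta\rangle|\le\theta/4+C\rho^2$.

*Step 2: differential inequalities.* In a frame parallel in $s$, the derivative of $D$ is $W$, and $\|W\|_{L^1}\le C\rho$. By Lemma 1(b), $p$ is locally Lipschitz, and the variation of $\sigma(D)$ contributes at most $C\rho^2$ to $p'$. Since $z\sigma(z)\ge|z|-1$, there is a constant $C_1\ge1$, independent of $\lambda$, such that almost everywhere
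$$p'\le-\theta+C_1\rho^2,\qquad|\rho'|\le3\theta+C_1\rho^2. \tag{5}$$
The inequality $1\le(1+|z|/m)b_m(z)$ gives $\rho\le1+e+\theta/m$. Multiply by $\rho$ and use $m\ge\sqrt\lambda\,\rho$:
$$\rho^2\le\rho(1+e)+\lambda^{-1/2}\theta. \tag{6}$$

*Step 3: integration.* For $0<a\le r$ put
$$I(a)=\int_{-a}^a\rho^2,\qquad\rho_\partial=\rho(-a)+\rho(a),\qquad\rho_*=\max_{[-a,a]}\rho .$$
By (5), $\int_{-a}^a\theta\le\rho_\partial+C_1I$ and $\rho_*\le4(\rho_\partial+C_1I)$. Since $\int_{-a}^a(1+e)\le3\hbar$, (6) gives
$$I\le(12\hbar+\lambda^{-1/2})(\rho_\partial+C_1I).$$
Choose $\hbar$ and $\lambda_0$ with $12\hbar+\lambda_0^{-1/2}\le1/(2C_1)$. Then $C_1I\le\rho_\partial$ and $\rho_*\le8\rho_\partial$.

Now $I^2\le\rho_\partial^2\le2I'$, so $(-1/I)'\ge\frac12$. Integrating over $[r/2,r]$ gives $I(r/2)\le4/r$. Hence some $a\le r/2$ has $I'(a)\le8/r^2$. For this $a$ we have $\rho_\partial\le4/r$, and so $\rho(0)\le32/r$. ∎

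## 4. Energy does not concentrate

**Lemma 3.** *Let $\lambda_k\to\infty$, and let $u_k$ be $\lambda_k$-solutions on $\mathbb R$ with bounded energy. Along a subsequence, $u_k$ converges in $C_{\rm loc}(\mathbb R,L^2)$ to a Floer trajectory $v$, and $e_k\,ds$ converges vaguely to a measure $\mathfrak e$ with $\mathfrak e(\mathbb R)\ge E(v)$. If $\rho(u_k(s_k))\to\infty$ for some bounded sequence $s_k$, then $\mathfrak e(\mathbb R)\ge E(v)+\hbar$.*

*Proof.* Choose a vague limit $\mathfrak e$. Let $\Sigma$ be the finite set of its atoms of mass at least $\hbar$. By Proposition 2, $\rho(u_k)$ is bounded on compact subsets of $\mathbb R\setminus\Sigma$.

The energy bound makes the maps $u_k:\mathbb R\to L^2$ uniformly $\frac12$-Hölder. They are pointwise precompact off $\Sigma$, so a subsequence converges in $C_{\rm loc}(\mathbb R,L^2)$ to some $v$. Off $\Sigma\times S^1$ the convergence is locally uniform and weak in $W^{1,2}_{\rm loc}$.

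On the whole cylinder, the distributional derivative $\partial_sv$ lies in $L^2$. Lower semicontinuity gives $\|\partial_sv\|^2ds\le\mathfrak e$. This proves both energy inequalities, because $\Sigma\neq\emptyset$ in the second case. It remains to show that $v$ is a smooth solution of Floer's equation.

Let $\phi$ be an $\mathbb R^d$-valued test function supported off $\Sigma\times S^1$, and let $\phi_k$ be its projection to $T_{u_k}M$. Then $\|D\phi_k(s)\|$ is bounded. Since $1-b_m(z)\le|z|/m$,
$$|\langle\partial_su_k+\gamma(u_k),\phi_k\rangle|=|\langle\gamma(u_k),(1-B)\phi_k\rangle|\le C/\lambda_k .$$
So $v$ solves Floer's equation almost everywhere. The equation shows that $\partial_tv$ is square integrable up to the circles $\Sigma\times S^1$. By Fubini's theorem, $v\in W^{1,2}_{\rm loc}(\mathbb R\times S^1)$.

Let $\mathsf J$ be the $d\times d$ matrix given by projection to $T_vM$ followed by $J_t(v)$. Let $X=X_H(t,v)$. The functions $\mathsf J$, $X$ and $\mathsf JX$ lie in $W^{1,2}_{\rm loc}$. From $\partial_sv=-\mathsf J\partial_tv+\mathsf JX$ and $\partial_tv=\mathsf J\partial_sv+X$ we obtain
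$$\Delta v=\partial_t\mathsf J\,\partial_sv-\partial_s\mathsf J\,\partial_tv+\partial_s(\mathsf JX)+\partial_tX .$$
By (F3), $v$ is continuous.

In local coordinates, a cutoff of $v$ now solves a linear equation with bounded right side, whose coefficients are uniformly close to those of $\bar\partial$. The Calderón–Zygmund inequality and a Neumann series in $L^2\cap L^4$ give $v\in W^{1,4}_{\rm loc}$. Elliptic bootstrapping [MS, Appendix B] shows that $v$ is smooth. ∎

Given a broken trajectory $(v^1,\dots,v^\ell)$ and times with $s_k^{j+1}-s_k^j\to\infty$, let $\bar u_k$ be the usual *pregluing*. It equals $v^j(s-s_k^j)$ when $s_k^j$ is the nearest of these times to $s$, except on unit intervals around the midpoints. There we interpolate with a fixed cutoff in an exponential chart at the intermediate orbit.

Until the end of §6 we assume the hypotheses of Theorem C.

**Proposition 4.** *Let $\lambda_k\to\infty$ and $u_k\in\mathcal M_{\lambda_k}$. Along a subsequence, $\sup_{k,s}\rho(u_k(s))<\infty$, and*
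$$\sup_s\|u_k(s)-\bar u_k(s)\|_{L^2}\to0$$
*for pregluings $\bar u_k$ of a broken Floer trajectory from $x$ to $y$.*

*Proof.* Consider subsequences, and times $s_k^1<\dots<s_k^\ell$ with diverging gaps, such that each $u_k(\cdot+s_k^j)$ converges as in Lemma 3 to a nonconstant trajectory $v^j$. Then $\sum E(v^j)\le E_0$, so (F1) bounds $\ell$. Make a choice with $\ell$ maximal.

By maximality, every limit of translates by times diverging from all the $s_k^j$ is a constant trajectory. So for every $\varepsilon>0$ there is $T$ with the following property. For large $k$, the loop $u_k(s)$ is within $L^2$ distance $\varepsilon$ of $\mathcal P$ whenever $|s-s_k^j|\ge T$ for all $j$.

For small $\varepsilon$, each of the $\ell+1$ intervals of such times is mapped into the neighbourhood of a single orbit. The first orbit is $x$ and the last is $y$. Hence $\ell\ge1$, the $v^j$ form a broken trajectory from $x$ to $y$, and the asserted uniform convergence holds.

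Suppose that $\rho(u_k(s_k))\to\infty$ along a further subsequence. We may assume that $s_k$ either stays at bounded distance from one $s_k^j$ or diverges from all of them. In both cases Lemma 3 gives $\sum E(v^j)+\hbar\le E_0$. This contradicts the hypothesis on $E_0$. ∎

It follows that there is $R$ such that, for all large $\lambda$,
$$\rho\le R\ \text{ along every }u\in\mathcal M_\lambda,\qquad m_\lambda=\lambda\ \text{ on }\{\rho\le R+1\}. \tag{7}$$
We may therefore work with constant mass.

## 5. A normal form that is uniform in $\lambda$

In a chart (2), put
$$Z=iP\partial_t\xi+\pi\xi,\qquad h=\gamma-Z=c'-\pi\xi .$$
Write $d$ for the derivative in $\xi\in U$. Differentiate $Z$ along a path and substitute $\partial_s\xi=P^{-1}(Y-c)$. This gives
$$\partial_sZ=(D_0+Q)Y+q,\qquad\text{where } D_0+Q=dZ\circ P^{-1}.$$
Here $Q$ is multiplication by a real matrix, and $Q=0$ at $\xi=0$. Both $Q$ and $q$ are affine in $\partial_t\xi$, with coefficients smooth in $(s,t,\xi(t))$.

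Thus $Z,\gamma,a,Q,q$ are smooth maps from $U$ to $L^2$, and $h$ is a smooth map to $H^1$. On bounded subsets of $U$ they and their derivatives are bounded, uniformly in $s$.

For $1\le\lambda\le\infty$ set
$$f_\lambda=D_0b_\lambda(D_0),\qquad w_\lambda=|f_\lambda|,\qquad\Delta_\lambda=b_\lambda(D_0+a)-b_\lambda(D_0),$$
$$\widetilde N_\lambda=q-f_\lambda h-Qb_\lambda(D_0)\gamma-(D_0+Q)\Delta_\lambda\gamma,\qquad N_\lambda=w_\lambda^{-3/4}\widetilde N_\lambda .$$
Substitution gives the identity
$$\partial_sZ+f_\lambda Z-w_\lambda^{3/4}N_\lambda=(D_0+Q)\big(Y+b_\lambda(D_0+a)\gamma\big). \tag{8}$$
So the left side vanishes for solutions of (4) with mass $\lambda$. The converse holds when $\|\xi\|_{H^1}$ is small, since $D_0+Q$ is then invertible.

**Lemma 5.** *On each bounded subset of $U$, the map $N_\lambda(s,\cdot)$ into $L^2$ and its first two derivatives are bounded, uniformly in $s$ and in large $\lambda\le\infty$. At $\xi=0$,*
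$$\|N_\lambda-N_\infty\|+\|dN_\lambda-dN_\infty\|\le C\lambda^{-1/4}.$$

*Proof.* The estimates leading to (9) include two derivatives in $\xi$. By Lemma 1, $b_\lambda(D_0)\gamma$ is $O(\lambda^{1/2})$ in $L^\infty$, and $\Delta_\lambda\gamma$ is $O(\lambda^{\kappa-1/2})$ in $H^\kappa$. Hence $\widetilde N_\lambda=O(\lambda^{1/2})$ in $L^2$.

Since $w_\lambda^{-2}=D_0^{-2}+\lambda^{-2}$, the operators $w_\lambda^{-3/4}$ and $|D_0|^{-3/4}$ differ by at most $\lambda^{-3/4}$ in norm. Replacing the first by the second changes $N_\lambda$ by $O(\lambda^{-1/4})$.

We next estimate three terms in $H^{-3/4}$, using $L^1\subset H^{-3/4}$:

* $D_0\Delta_\lambda\gamma=O(\lambda^{-1/4})$, by the case $\kappa=\frac14$.
* $Q\Delta_\lambda\gamma=O(\lambda^{-1/2})$, by the case $\kappa=0$.
* $(f_\lambda-D_0)h=O(\lambda^{-3/4})$, because $1-b_\lambda(z)\le(|z|/\lambda)^{3/4}$.

Therefore
$$N_\lambda=|D_0|^{-3/4}\big(q-D_0h-Qb_\lambda(D_0)\gamma\big)+O(\lambda^{-1/4}). \tag{9}$$
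The bracket and its derivatives are bounded in $L^1$, which proves the first claim. At $\xi=0$ we have $Q=0$, and $\gamma$ is smooth, so $\|(1-b_\lambda(D_0))\gamma\|\le C/\lambda$. The second claim follows from (9). ∎

Let $\Pi^\pm$ be the positive and negative spectral projections of $D_0$. The operator $(\partial_s+f_\lambda)^{-1}w_\lambda^{3/4}$ is convolution with the kernel
$$\Gamma_\lambda(s)=\pm w_\lambda^{3/4}e^{-|s|w_\lambda}\Pi^\pm\qquad(\pm s>0).$$
Since $w_\lambda\ge\frac12$, we have $\|\Gamma_\lambda(s)\|\le C|s|^{-3/4}e^{-|s|/4}$. Also $w_\lambda^{-1}\to w_\infty^{-1}$ in norm, so $\Gamma_\lambda(s)\to\Gamma_\infty(s)$ in norm for $s\ne0$. Dominated convergence gives
$$\int_{\mathbb R}\|\Gamma_\lambda-\Gamma_\infty\|\,ds\to0. \tag{10}$$
Let $\Pi_K$ be the projection onto $|D_0|>K$, where $K\ge1$. On its range $w_\lambda\ge\min(K,\lambda)/\sqrt2$. So for fixed $\delta>0$,
$$\|\Pi_Ke^{-\delta w_\lambda}\|+\int_{\mathbb R}\|\Pi_K\Gamma_\lambda\|\,ds\le C\min(K,\lambda)^{-1/4}. \tag{11}$$

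**Lemma 6.** *Let $u_k\in\mathcal M_{\lambda_k}$ and $s_k\in\mathbb R$. Suppose that $\lambda_k\to\infty$, or that $\lambda_k=\lambda$ is fixed and sufficiently large. Then $(u_k(s_k))$ is precompact in $\mathcal L$.*

*Proof.* Translate so that $s_k=0$. By (7), $\|\partial_su_k(s)\|$ and $\|\partial_tu_k(s)\|$ are bounded in terms of $R$. So the $u_k$ are equicontinuous on the cylinder, and we may assume that they converge locally uniformly.

There are finitely many $s$-independent charts and a $\delta>0$, depending only on $R$, such that each segment $u_k|_{[s-\delta,s+\delta]}$ lies in one of the charts with $|\xi|\le r_0/2$. For fixed $s$, one chart then contains these segments for all large $k$. In it, (8) gives
$$Z_k(s)=e^{-\delta w_{\lambda_k}}\big(\Pi^+Z_k(s-\delta)+\Pi^-Z_k(s+\delta)\big)+\int_{-\delta}^\delta\Gamma_{\lambda_k}(s')N_{\lambda_k}(\xi_k(s-s'))\,ds'. \tag{12}$$

Put $\Omega(s)=\limsup_{k,l\to\infty}\|u_k(s)-u_l(s)\|_{H^1}$, a bounded function of $s$. Because of the uniform convergence, $\Omega(s)$ is comparable to the corresponding upper limits of $\|\xi_k-\xi_l\|_{H^1}$ and $\|Z_k-Z_l\|$. The constants depend only on $R$. Moreover $Z_k(s)$ converges weakly, so applying $\Pi_K$ does not change the last upper limit.

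If $\lambda_k\to\infty$, then (11), (12) and Lemma 5 give $\Omega(s)\le CK^{-1/4}$ for every $K$. Hence $\Omega=0$.

If $\lambda$ is fixed, subtract the equations (12) for $k$ and $l$, and take $K=\lambda$. The Lipschitz bound in Lemma 5 and dominated convergence give $\Omega(s)\le C\lambda^{-1/4}\sup\Omega$. For large $\lambda$ this again forces $\Omega=0$. ∎

Lemma 6 proves Theorem C(ii). It also improves the convergence in Proposition 4 to
$$\sup_s\|u_k(s)-\bar u_k(s)\|_{H^1}\to0, \tag{13}$$
because both $u_k(s_k)$ and $\bar u_k(s_k)$ are precompact in $H^1$ for any times $s_k$.

## 6. Transversality and the bijection

### 6.1 The linearised problem

Let $\bar u$ be a Floer trajectory or a pregluing. Choose a frame along it that is parallel in $s$. By exponential decay this is a reference, and it converges at both ends.

Put $\mathcal X=C_0(\mathbb R,H^1)$ and $\mathcal Y=C_0(\mathbb R,L^2)$. On a small ball about $0$ in $\mathcal X$ define
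$$\mathcal F_\lambda(\xi)=Z(\xi)-\Gamma_\lambda*N_\lambda(\xi).$$
This takes values in $\mathcal Y$, since $N_\lambda(s,0)\to0$ as $s\to\pm\infty$.

The map $\xi\mapsto Z(s,\xi)$ is a local diffeomorphism $H^1\to L^2$ at $0$, uniformly in $s$. For finite $\lambda$, the operator $\partial_s+f_\lambda:C^1_0(\mathbb R,L^2)\to\mathcal Y$ is an isomorphism. So for large finite $\lambda$, (8) shows that the zeros of $\mathcal F_\lambda$ are exactly the connecting $\lambda$-solutions in the ball.

In the coordinate $Z$, the linearised equation at such a solution is $(\partial_s+f_\lambda)\circ d\mathcal F_\lambda\circ dZ^{-1}$. The operator $d\mathcal F_\lambda\circ dZ^{-1}-1$ maps $\mathcal Y$ into $C_0^1$. By (F2), transversality therefore holds if $d\mathcal F_\lambda$ is onto, and the tangent space of the intersection is then $\ker d\mathcal F_\lambda$.

By Lemma 5 and (10), the derivatives $d\mathcal F_\lambda$ are uniformly Lipschitz, and
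$$\mathcal F_\lambda(0)\to\mathcal F_\infty(0),\qquad d\mathcal F_\lambda(0)\to d\mathcal F_\infty(0)\quad\text{in norm}. \tag{14}$$
These statements are uniform over references with common bounds.

Let $L=\partial_s+D_0+S(s,t)$ be the linearisation of $Y+\gamma$ at $\xi=0$, which is the linearised Floer operator. Let $G=(\partial_s+D_0)^{-1}$. Linearising (8) for $\lambda=\infty$ gives
$$d\mathcal F_\infty(0)\eta=D_0(1+GS)\eta+G\big(dQ[\eta]\,(\partial_s\bar u+\gamma(\bar u))\big). \tag{15}$$

**Lemma 7.** *If $L:W^{1,2}\to L^2$ is onto, then $1+GS:\mathcal X\to\mathcal X$ is onto and has the same kernel as $L$.*

*Proof.* Suppose that $A=D_0+S_0(t)$ is self-adjoint and invertible, with $S_0$ smooth. By the spectral theorem, $(\partial_s+A)^{-1}$ is convolution with a kernel whose operator norm on $H^1$ decays exponentially. It is thus bounded on $\mathcal X$, on $L^2(\mathbb R,H^1)$, and from the latter space to the former. By a Neumann series, the first two properties persist under uniformly $C^1$-small, $s$-dependent changes of $S_0$. So on each end of the cylinder, $L$ agrees with an operator that has such an inverse.

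Let $g\in\mathcal X$. Solving on the two ends and cutting off gives $\eta_1\in\mathcal X$ such that $g_1=g-L\eta_1\in\mathcal X$ has compact support. Choose $\eta_2\in W^{1,2}$ with $L\eta_2=g_1$. Then $\eta_2=G(g_1-S\eta_2)\in\mathcal X$. Hence $L\eta=g$ is solvable in $\mathcal X$ for every $g\in\mathcal X$. Solving $L\eta=-Sg$ gives $(1+GS)(g+\eta)=g$, which proves surjectivity.

If $\eta\in W^{1,2}$ and $L\eta=0$, then $\eta=-GS\eta\in\mathcal X$. Conversely, let $\eta\in\mathcal X$ satisfy $(1+GS)\eta=0$, so that $L\eta=0$. For a cutoff $\beta$ at either end, $L(\beta\eta)=\beta'\eta$ has compact support, so $\beta\eta\in L^2(\mathbb R,H^1)$. The equation then gives $\eta\in W^{1,2}$. ∎

### 6.2 Proof of Theorem C(i)

Suppose that (i) fails for some $u_k\in\mathcal M_{\lambda_k}$ with $\lambda_k\to\infty$. Pass to a subsequence satisfying (13). For large $k$ the paths $u_k$ and $\bar u_k$ are homotopic, so
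$$\mu(u_k)=\sum_j\mu(v^j)\ge\ell\ge1. \tag{16}$$

Transport a fixed frame at $x$ along $\bar u_k$, and also successively along the $v^j$. Exponential decay gives common bounds for all these references. By (13), the coordinate $\xi_k$ of $u_k$ in the chart at $\bar u_k$ tends to $0$ in $\mathcal X$.

Let $L_k=\partial_s+D_0+S_k$ be the operator of $\bar u_k$. The error $\partial_s\bar u_k+\gamma(\bar u_k)$ tends to zero uniformly. So (14) and (15) give
$$d\mathcal F_{\lambda_k}(\xi_k)=D_0(1+GS_k)+o(1). \tag{17}$$

Let $S_k^j$ be the zero-order term for $v^j(\cdot-s_k^j)$. By regularity and Lemma 7, the operators $1+GS_k^j$ have right inverses $T_k^j$ with norms independent of $k$.

Choose cutoffs $\beta_j$, depending on $k$, with $\sum\beta_j^2=1$ and $\|\beta_j'\|_\infty\to0$. We require the support of $\beta_j$ to extend at most two thirds of the way from $s_k^j$ to each neighbouring time. On that support $S_k-S_k^j\to0$ uniformly in $C^1$. Also $[G,\beta_j]=-G\beta_j'G\to0$. Hence
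$$(1+GS_k)\sum_j\beta_jT_k^j\beta_j=1+o(1).$$
So $1+GS_k$ has a uniformly bounded right inverse for large $k$.

The same patching, with right inverses $L^2\to W^{1,2}$, shows that $L_k$ is onto. By Lemma 7 and (F1), the kernel of $1+GS_k$ has dimension $\mu(u_k)$. By (17), $d\mathcal F_{\lambda_k}(\xi_k)$ is onto for large $k$, with kernel of the same dimension. So (i) holds for $u_k$, a contradiction. ∎

### 6.3 Proof of Theorem C(iii)

By (13) and (16), any sequence of index-one elements of $\mathcal M_{\lambda_k}$ with $\lambda_k\to\infty$ has a subsequence that converges, after translation, to a single index-one element of $\mathcal M_\infty$. The convergence is in $H^1$, uniformly in $s$. Taking $\lambda_k=\infty$ and using (F1) shows that $\mathcal M_\infty$ has finitely many such elements modulo translation. Choose a representative $v$ of each with $\partial_sv(0)\ne0$.

*Existence.* Use $v$ as the reference, so that $\mathcal F_\infty(0)=0$. Put $\Lambda(\xi)=\langle\xi(0),\partial_sv(0)\rangle$. By (15) and Lemma 7, $d\mathcal F_\infty(0)$ is onto with kernel $\mathbb R\,\partial_sv$. So $(d\mathcal F_\infty(0),\Lambda)$ is an isomorphism $\mathcal X\to\mathcal Y\times\mathbb R$.

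Apply the contraction principle, using (14) and the uniform Lipschitz bound. There is a ball about $0$, of radius independent of $\lambda$, in which $(\mathcal F_\lambda,\Lambda)$ has exactly one zero $\xi_\lambda$ for large $\lambda$. Moreover $\xi_\lambda\to0$. The corresponding flow line $v_\lambda$ is homotopic to $v$, so it lies in $\mathcal M_\lambda$ and has index one.

*Injectivity.* Suppose that $v_\lambda=v'_\lambda(\cdot+s_\lambda)$ along a sequence $\lambda\to\infty$. Then $v'(\cdot+s_\lambda)\to v$ uniformly. Since $v$ is nonconstant, the $s_\lambda$ are bounded. So $v'$ is a translate of $v$.

*Surjectivity.* Suppose there are index-one elements $u_k\in\mathcal M_{\lambda_k}$, with $\lambda_k\to\infty$, that are not translates of any $v_{\lambda_k}$. After translation, a subsequence converges uniformly to one of the representatives $v$.

Apply $\Lambda$ to the coordinate of $v(\cdot+s)$. The resulting function of $s$ vanishes at $0$ and has positive derivative there. By the intermediate value theorem, there are $s_k\to0$ such that the coordinate of $u_k(\cdot+s_k)$ lies in $\ker\Lambda$. This coordinate tends to $0$ in $\mathcal X$, so it equals $\xi_{\lambda_k}$ for large $k$. This is a contradiction, and Theorem C is proved. ∎

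*Orientations.* The segment from $d\mathcal F_\infty(0)$ to $d\mathcal F_\lambda(\xi_\lambda)$ consists of surjective operators. Their kernels are lines on which $\Lambda\ne0$. We orient $W^u(x)\cap W^s(y)$ along $v_\lambda$ by transporting the Floer–Hofer orientation [FH] of $\ker L$ along this segment. The flow direction at $s=0$ is $-P^{-1}b_\lambda(D)\gamma$. It converges in $L^2$ to $\partial_sv(0)$, so $\Lambda$ is positive on it for large $\lambda$. Hence $v_\lambda$ and $v$ have the same sign.

## 7. Completion of the proofs

### 7.1 Proof of Theorem B

There are finitely many pairs $x,y$, so we may treat each separately.

In case (a), all paths from $x$ to $y$ have the same energy. If $x\ne y$, take this energy as $E_0$ in Theorem C. If $x=y$, only the constant orbit occurs, and it is transverse by hyperbolicity.

In case (b), two paths from $x$ to $y$ differ in homology by a spherical class $A$. This changes $E$ by $\omega(A)$ and $\mu$ by $2c_1(A)$. So the parity of $\mu$ depends only on $x,y$, and
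$$E=\tfrac\tau2\mu+c(x,y),\qquad c(x,x)=0.$$
For $x=y$, nonconstant flow lines and Floer trajectories therefore have $\mu\ge2$.

For $x\ne y$, let $\mu_0\in\{1,2\}$ have the parity of $\mu$, and put $E_0=\frac\tau2\mu_0+c(x,y)$. By (F1), every broken Floer trajectory from $x$ to $y$ has index at least $\mu_0$, and hence energy at least $E_0$. The paths with $\mu\le2$ are exactly those with $E\le E_0$. Theorem C applies.

In both cases the two complexes have the same generators, and each matrix entry of the two differentials counts sets that are in bijection. ∎

### 7.2 The Liouville case

On the end of $M$, the metrics $\omega(\cdot,J_t\cdot)$ are conical, with radius $r$ the square root of the Liouville coordinate. An invariant unitary connection exists, for instance the one obtained by the canonical correction of the Levi-Civita connections. Choose a proper embedding in $\mathbb R^d$ that is homogeneous of degree one in $r$ on the end. The induced metric is uniformly equivalent to the given ones.

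Compactness of $M$ was used in four ways.

*The bound (3).* On the end, $F$ and $W$ are built from $\partial_su$ and $\gamma$ using dilation-invariant tensors of type $(1,j)$ with $j\ge1$. These have norm $O(r^{1-j})$, so (3) holds.

*Loops with $\rho\le R$ lie in a compact set.* Since $X_H$ preserves $r$ on the end, the oscillation of $r$ along such a loop is bounded in terms of $R$. Suppose that $r_k=\max r(x_k)\to\infty$ for a sequence of such loops. Dilating by $1/r_k$ gives loops near $\{r=1\}$ with $\|\dot x-X_H\|\to0$, for the linear Hamiltonian on the cone. A subsequence converges to a 1-periodic orbit, contrary to the choice of slope.

*The coefficients in Lemma 3.* The coefficient $\mathsf J$ is homogeneous of degree zero and $X_H$ of degree one. So $\mathsf J$, $X$ and $\mathsf JX$ still lie in $W^{1,2}_{\rm loc}$ whenever $v$ does, and $X\in L^2_{\rm loc}$ whenever $v\in L^2_{\rm loc}$.

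*The facts (F1).* By Proposition 2 and the second point, each Floer trajectory has precompact image. Those of energy at most $\hbar$ lie in one fixed compact set. So (F1) applies.

The rest of the proof is unchanged. This case includes cotangent bundles, with Hamiltonians that are linear at infinity rather than quadratic as in [ASt].

### 7.3 Proof of Corollary D

Take the flat connection, so that $D=J_0\partial_t$. After rescaling time, the gradient equation on $H^{1/2}$ is
$$\partial_su=-b_\lambda(D)\big(Du+\nabla H(u)\big).$$
This is (4) with the mass equal to $\lambda$ everywhere.

Along a connecting orbit, $b_\lambda(D)\nabla H(u)$ is a continuous curve in $H^1$ with limits at both ends. On loops of mean zero, $Db_\lambda(D)$ is bounded, self-adjoint and invertible in both $H^{1/2}$ and $H^1$. Applying $(\partial_s+Db_\lambda(D))^{-1}$ shows that $u$ is a connecting orbit in $H^1$.

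In (3) we now have $W=0$ and $\|F\|\le C\|\gamma\|$. In the notation of §3,
$$p'\le-2\theta+C\|\gamma\|^2,\qquad|\rho'|\le2\theta+C\|\gamma\|^2,\qquad\|\gamma\|^2\le e+\theta/\lambda .$$
For large $\lambda$ this gives $p'\le-\theta+Ce$ and $|\rho'|\le3\theta+Ce$. Integration over $\mathbb R$ yields $\rho\le1+CE(u)$, which is bounded independently of $u$ and $\lambda$. By (1) and (7), this flow and the flow of $V_\lambda$ have the same connecting orbits for large $\lambda$, and they agree in an $H^1$ neighbourhood of them.

It remains to check transversality in $H^{1/2}$. The operator $\partial_s+b_\lambda(D)(D+\pi):C_0^1\to C_0$ is invertible for curves in either $H^{1/2}$ or $H^1$. The linearised equation differs from it by a map $C_0(\mathbb R,H^{1/2})\to C_0(\mathbb R,H^1)$. So the linearised equation has the same kernel in both settings, and surjectivity in $H^1$ implies surjectivity in $H^{1/2}$. Theorem B(a) completes the proof. ∎
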